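\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Mass-critical NLS in negative curvature]{Global well-posedness and scattering for the mass-critical Schr\"odinger equation on negatively curved manifolds and symmetric spaces}
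\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35R01, 35P25, 42B20}

\begin{abstract}
We prove that the mass-critical nonlinear Schr\"odinger equation is globally well-posed in $L^2$ on every Cartan--Hadamard manifold of dimension $d\ge2$ with bounded geometry and curvature bounded above by a negative constant, and on every Riemannian symmetric space of noncompact type. The data are arbitrary in the defocusing case. In the focusing case their mass lies below that of the Euclidean ground state, which is the exact threshold for uniform spacetime bounds. On symmetric spaces of any rank, all defocusing solutions scatter.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the mass-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=F(u):=\mu|u|^{4/d}u,\qquad u(0)=u_0\in L^2(M),
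\end{equation}
on a Riemannian manifold $(M,\mathbf g)$ of dimension $d\ge2$. It is defocusing if $\mu=1$ and focusing if $\mu=-1$. We construct global solutions from large data without symmetry, on negatively curved manifolds that need have no symmetry either.

\subsection{Setup}
Throughout, $M$ is complete and simply connected, and it belongs to one of two classes.
\begin{itemize}
\item[(N)] The curvature tensor and each of its covariant derivatives are bounded, and the sectional curvature is at most $-\kappa^2<0$.
\item[(S)] $M$ is a symmetric space of noncompact type, of any rank, with a multiple of the Killing metric.
\end{itemize}
Class (N) contains $\h^d$ and the universal cover of every closed negatively curved manifold. It imposes no asymptotic behavior at infinity. Class (S) contains spaces with flats, such as $SL_n(\R)/SO(n)$ and $\h^2\times\h^2$.

The mass $m(u)=\|u(t)\|_{L^2}^2$ is conserved. On $\R^d$ it is also scale invariant, as is the spacetime $L^p$ norm with
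\[
p=2+\tfrac4d .
\]
Let $Q$ be the positive radial decaying solution of $\Delta Q+Q^{1+4/d}=Q$ on $\R^d$. We put $m_*=\infty$ if $\mu=1$, and $m_*=\|Q\|^2_{L^2(\R^d)}$ if $\mu=-1$.

\subsection{History}
On $\R^d$, the large-data theory began with the refined Strichartz inequalities and profile decompositions of \cite{Bou,MV,BV}. Using the method of minimal blow-up solutions \cite{KM,TVZ08}, the radial case was treated in \cite{TVZ07,KTV}. Dodson \cite{D1,D2,D3} then proved global well-posedness and scattering for all data of mass below $m_*$.

On $\h^d$, dispersive estimates and the small-data and subcritical theories were developed in \cite{Ban,AP,IS}, and the focusing equation was studied in \cite{BD}. The linear and small-data theory on symmetric spaces of any rank is in \cite{AMPVZ}. Ionescu, Pausader and Staffilani \cite{IPS} solved the defocusing energy-critical problem on $\h^3$, using the Euclidean theorem as a black box; see \cite{ZZZ} for higher dimensions.

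The closest result to ours is that of Wilson and Yu \cite{WY}, who obtained global well-posedness and scattering for the defocusing equation \eqref{NLS} on $\h^3$ with radial data. For nonradial data on $\h^2$, Gavrus \cite{Gav} proved global well-posedness of the defocusing equation in $H^\sigma$, $\sigma>4/7$.

\subsection{Motivation}
One would like to know whether Dodson's theorem survives on a general negatively curved space. The obstacle is that concentration in $L^2$ need not be Euclidean. A wave packet of width $\ell\ll1$ and frequency $\xi$ stays concentrated for a time $\ell^2$, during which it travels a distance of order $|\xi|\ell^2$. When this distance is comparable to one, the packet feels the curvature, however small $\ell$ is. Its envelope then solves
\begin{equation}\label{NLSA}
i\partial_sv+\Delta v+\ip{A(s)y,y}v=F(v),\qquad y\in\R^d,
\end{equation}
where $-A(s)$ is a multiple of the Jacobi operator along a geodesic. The potential is anisotropic, so the lens transform does not remove it. Such profiles do not occur for radial data or at the energy level.

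Variable curvature brings two more difficulties. There is no Fourier transform from which to derive linear estimates, and there is no global Morawetz estimate in general.

\subsection{Main results and discussion}

\begin{theorem}\label{main}
Let $M$ be of class {\rm(N)} or {\rm(S)}, and let $m<m_*$.
\begin{enumerate}
\item For every $u_0\in L^2(M)$ of mass at most $m$, \eqref{NLS} has a unique global solution $u\in C(\R;L^2)\cap L^p_{\rm loc}(\R;L^p)$. It conserves mass and depends continuously on $u_0$, locally uniformly in time.
\item For every interval $I$,
\[
\int_I\int_M|u|^p\le C(M,m)\,(1+|I|).
\]
\item If $\mu=-1$, no such bound holds for solutions of mass $m_*$, even on arbitrarily short intervals.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{scat}
Let $M$ be of class {\rm(S)} and $\mu=1$. Every solution of mass at most $m$ satisfies $\|u\|_{L^p(\R\times M)}\le C(M,m)$. In particular there are $u_\pm\in L^2(M)$ with
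\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{L^2}=0 .
\]
\end{theorem}

\begin{remark}
Scattering cannot be expected throughout class (N). If the curvature is close to zero on a large ball and close to $-1$ far away, then $-\Delta$ has an eigenvalue below its essential spectrum, from which small standing waves bifurcate. We make no claim about focusing scattering in class (S).
\end{remark}

The proof has three main parts.

The first is a dispersive estimate (Proposition \ref{kernel}): the Hadamard expansion of the Schr\"odinger kernel is valid uniformly on $M\times M$. The argument draws on \cite{Ber} and on the long-time semiclassical analysis of \cite{AN,NZ}. Related Strichartz estimates are in \cite{BGH,HSTZ}.

The second is an inverse Strichartz theorem (Proposition \ref{inverse}). The reduction to one time scale is in the spirit of Jao, Killip and Visan \cite{JKV} and Jao \cite{Jao}, who treated potentials on $\R^d$. We then apply Lee's bilinear estimate \cite{Lee}, with a Whitney decomposition and rescaling as in \cite{Lee,BS}. Combined with the scheme of \cite{KM,IP,IPS} and with Dodson's theorem, this shows that a minimal counterexample to Theorem \ref{main} is a nonlinear Gaussian beam (cf.\ \cite{Ral}), governed by \eqref{NLSA}.

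The third is a rigidity theorem for \eqref{NLSA} (Proposition \ref{rigidA}); the isotropic equation was studied in \cite{Car}. We compare a compact solution with its translates along the stable and unstable directions of the Jacobi equation. Together with the double Duhamel argument of \cite{CKSTT,Tao}, this gives $H^1$ regularity. An interaction virial estimate, of the kind used in \cite{D3}, then gives a contradiction. For Theorem \ref{scat} we use time translates instead, as in Kato's $H^2$ theory \cite{Kato}, and a Morawetz estimate modeled on \cite{IS}.

Sections \ref{prelim} and \ref{local} contain the preliminaries and the local theory. Section \ref{proofs} derives both theorems from four propositions. Sections \ref{disp}--\ref{inv} treat the linear theory and the approximation of beams, and Sections \ref{seckey} and \ref{rigid} prove the four propositions.

\section{Preliminaries}\label{prelim}

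\subsection{Notations}
We write $H=-\Delta$, and $Z(I)$ for $L^p(I\times M)$ or $L^p(I\times\R^d)$. Implicit constants may depend on $M$, on fixed cutoffs, and on a bound for the mass. We pass to subsequences without relabeling.

We work in two settings. In the \emph{local setting}, $M$ and $\mu$ are as in Theorem \ref{main}, and time intervals on $M$ have length at most $2$. In the \emph{global setting}, $M$ and $\mu$ are as in Theorem \ref{scat}, and time intervals are arbitrary.

\subsection{Geometry}
Fix a pole $y\in M$. Put $r=\dist(y,\cdot)$, $D=r^2/2$ and $X=\nabla D=r\partial_r$, and let $\Theta$ be the volume density in normal coordinates at $y$. Then
\begin{equation}\label{geom}
\mathbf g\le\Hess D\ls(1+r)\mathbf g,\qquad X\log\Theta=\Delta D-d,\qquad \Theta\ge1,\qquad \Theta^{-1/2}\ls e^{-cr}.
\end{equation}
For the last bound, note that $\mathrm{Ric}\le-c_0<0$ in both classes. The Riccati equation gives $\partial_r\Delta r\ge c_0-(\Delta r)^2$, and hence $\Delta r\ge\sqrt{c_0}$.

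The Hadamard coefficients are the smooth functions defined by
\[
b_0=1,\qquad (X+j)b_j=i\Theta^{1/2}\Delta(\Theta^{-1/2}b_{j-1}).
\]
At bounded distance they are uniformly smooth in both points. The parametrix
\[
E_N(t)=(4\pi it)^{-d/2}e^{ir^2/4t}\,\Theta^{-1/2}\sum_{j=0}^Nt^jb_j
\]
satisfies
\begin{equation}\label{Eerr}
(i\partial_t+\Delta)E_N=(4\pi it)^{-d/2}e^{ir^2/4t}\,t^N\Delta(\Theta^{-1/2}b_N).
\end{equation}

\begin{lemma}\label{temp}
Every covariant derivative of $D$, $\log\Theta$ and $b_j$ is bounded by a polynomial in $r$, uniformly in the pole.
\end{lemma}

\begin{proof}
Differentiate $|\nabla D|^2=2D$ a total of $k\ge3$ times. For $T=\nabla^kD$ this gives
\[
\nabla_XT+\sum_{i=1}^k(\Hess D)_iT-T=T',
\]
where $(\Hess D)_i$ acts on the $i$th slot, and $T'$ is a polynomial in lower derivatives of $D$ and in the curvature and its derivatives. By \eqref{geom}, $r\partial_r|T|+(k-1)|T|\le|T'|$. Integrating along rays proves the claim for $D$ by induction.

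Similarly, if $(X+j)b=f$, then $r\partial_r|\nabla^kb|+(j+k)|\nabla^kb|$ is bounded by $|\nabla^kf|$ plus polynomially bounded multiples of $|\nabla^ib|$, $1\le i<k$. This applies to $\log\Theta$, which vanishes at the pole, and then to each $b_j$.
\end{proof}

\subsection{Spectral multipliers}
For smooth $\psi$ on $[0,\infty)$ supported in $[0,4]$, and $\la\ge1$, put $\psi_\la=\psi(H/\la^2)$. We call $\psi$ \emph{annular} if it is supported in $[\frac14,4]$. Fix $\psi^0$ with $0\le\psi^0\le1$, equal to $1$ on $[0,1]$, and put $P_{\le\la}=\psi^0_\la$.

The Fourier transform of $\omega\mapsto e^{-it\omega^2}\psi(\omega^2/\la^2)$ is $O(\la(\la|\sigma|)^{-K})$ for $|\sigma|\ge5\la|t|$, for every $K$. Finite speed of propagation for $\cos(\sigma\sqrt H)$ \cite{CGT} and the Sobolev inequality give $\|\psi_\la\delta_x\|_2\ls\la^{d/2}$ and
\begin{equation}\label{FS}
\|e^{it\Delta}\psi_\la\delta_x\|_{L^2(\dist(x,\cdot)\ge\sigma)}\ls\la^{d/2}(\la\sigma)^{-K},\qquad
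\|\one_Be^{it\Delta}\psi_\la\one_{B'}\|_{2\to2}\ls(\la\sigma)^{-K},
\end{equation}
whenever $\sigma\ge\max(10\la|t|,1/\la)$ and $\dist(B,B')\ge\sigma$. By elliptic regularity, the first bound also holds for derivatives, with a factor $\la$ for each.

At $t=0$, it shows that $\psi_\la\delta_x$ is $O(1)$ in $L^1(B(x,1))$ and $O(\la^{-\infty})$ in $L^2$ outside that ball. For annular $\psi$ we may factor out $(H/\la^2)^k$, and so
\begin{equation}\label{bern}
\|\psi_\la w\|_\infty\ls\la^{-2k}\big(\|H^kw\|_\infty+\la^{-K}\|H^kw\|_2\big).
\end{equation}

\subsection{Dispersive and Strichartz estimates}
Let $K_t(x,y)$ be the kernel of $e^{it\Delta}$. The following is proved in Section \ref{disp}.

\begin{proposition}\label{kernel}
Let $N$ be large in terms of $d$, and let $\psi$ be annular.
\begin{itemize}
\item[(a)] $K_t=E_N(t)+O(1)$ uniformly on $M\times M$ for $0<t\le1$. In particular, $|K_t(x,y)|\ls|t|^{-d/2}e^{-c\dist(x,y)}+1$ for $0<|t|\le1$.
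\item[(b)] $\|e^{it\Delta}\psi_\la\|_{1\to\infty}\ls|t|^{-d/2}(\la|t|)^{-1}$ for $1/\la\le|t|\le1$.
\item[(c)] In class {\rm(S)}, $\|e^{it\Delta}\psi_\la\|_{1\to\infty}\ls_k\la^d(\la|t|)^{-k}$ for all $k$, if $\la$ is large and $\la|t|\ge1$.
\end{itemize}
\end{proposition}

By interpolation and, for large time, by the dispersive estimate of \cite{AMPVZ},
\begin{equation}\label{decay}
\|e^{it\Delta}\|_{p'\to p}\ls|t|^{-2/p}\ \ (|t|\le1),\qquad
\|e^{it\Delta}\|_{p'\to p}\ls|t|^{-3/2}\ \ (|t|\ge1,\text{ class (S)}).
\end{equation}
The $TT^*$ argument \cite{KT} gives, in both settings and for $t_0\in I$,
\[
\|u\|_{L^\infty L^2\cap Z(I)}\ls\|u(t_0)\|_2+\|(i\partial_t+\Delta)u\|_{L^1L^2+L^{p'}_{t,x}} .
\]
In class (S) the large-time decay is integrable, so Young's inequality also gives
\begin{equation}\label{ell2}
\sum_{j\in\mathbb Z}\|e^{it\Delta}f\|_{Z([j,j+1])}^2\ls\|f\|_2^2 .
\end{equation}

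\subsection{The limiting equations}
A smooth symmetric matrix function $A(s)$ is \emph{repulsive} if it is bounded with all its derivatives and there is a fixed orthogonal splitting $\R^d=V_0\oplus V_1$, $V_1\ne0$, with $A(s)=0$ on $V_0$ and $A(s)\ge c>0$ on $V_1$. Any sequence of time translates of $A$ has a subsequence converging in $C^\infty_{\rm loc}$ to a repulsive matrix with the same constants.

The linear propagator $U_A(s,s')$ of \eqref{NLSA} is unitary and preserves the Schwartz space. By Mehler's formula its kernel is a constant times $(\det B)^{-1/2}e^{i(\text{quadratic})}$, where $B''=4AB$, $B(s')=0$ and $B'(s')=2\,\mathrm{Id}$. The Riccati argument used for \eqref{geom} gives
\begin{equation}\label{decayA}
\|U_A(s,s')\|_{1\to\infty}\ls|s-s'|^{-d/2}e^{-c|s-s'|}.
\end{equation}
So the Strichartz estimates hold for \eqref{NLSA} globally in time.

For $z=(a,\eta)\in\R^{2d}$, let $W(z)f(y)=e^{i\eta\cdot(y-a/2)}f(y-a)$. Then $W(z)W(z')=e^{i\sigma(z,z')/2}W(z+z')$, where $\sigma(z,z')=\eta\cdot a'-\eta'\cdot a$. A \emph{trajectory} is a solution of
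\[
\dot a=2\eta,\qquad\dot\eta=2A(s)a .
\]
We write $\mathcal F(s,s')$ for this linear flow, which preserves $\sigma$. If $v$ solves \eqref{NLSA} and $z(s)$ is a trajectory, then $W(z(s))v(s)$ also solves \eqref{NLSA}.

On $V_1\times V_1$ the flow is uniformly hyperbolic, as for the Jacobi equation in negative curvature \cite{Ebe}. Thus
\begin{equation}\label{split}
\R^{2d}=(V_0\times V_0)\oplus E^-(s)\oplus E^+(s),
\end{equation}
with uniformly bounded projections. The subspaces are invariant, and $|\mathcal F(s\mp T,s)z|\ls e^{-cT}|z|$ for $z\in E^\pm(s)$ and $T\ge0$.

\section{Local Theory, Stability and Frames}\label{local}

The next statement follows from the Strichartz estimates and the inequality $|F(u)-F(v)|\ls(|u|+|v|)^{4/d}|u-v|$, exactly as on $\R^d$ \cite{Caz,TVZ08}.

\begin{proposition}\label{LWP}
The following hold for \eqref{NLS} in either setting, and for \eqref{NLSA} with $A$ zero or repulsive.
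\begin{enumerate}
\item Data in $L^2$ have a unique maximal solution, which conserves mass. It extends past any finite time up to which its $Z$ norm is finite. Where global Strichartz estimates hold, a finite $Z$ norm on a half-line implies scattering.
\item If the linear evolution of the data has $Z(I)$ norm $\delta\le\delta_0$, then the solution exists on $I$ and has $Z(I)$ norm at most $2\delta$.
\item Let $v$ solve the equation on $I$ up to an error $e$, with $\|v\|_{L^\infty L^2\cap Z(I)}\le B$. If $\eps=\|u(t_0)-v(t_0)\|_2+\|e\|_{L^1L^2+L^{p'}_{t,x}}$ is small in terms of $B$, then the solution $u$ exists on $I$ and $\|u-v\|_{L^\infty L^2\cap Z(I)}\le C(B)\eps$.
\end{enumerate}
\end{proposition}

\begin{theorem}[Dodson \cite{D1,D2,D3}]\label{Dodson}
For $A=0$, every solution of \eqref{NLSA} of mass less than $m_*$ is global and lies in $Z(\R)$.
\end{theorem}

\begin{definition}
A \emph{concentrating frame} is a sequence $(t_n,x_n,\xi_n,\ell_n)$ with $\xi_n\in T_{x_n}M$, $\ell_n\to0$ and $\ell_n^2|\xi_n|\to\beta\in[0,\infty)$. Let $\gamma_n$ be the geodesic with $\gamma_n(t_n)=x_n$ and $\dot\gamma_n(t_n)=2\xi_n$. Identify the tangent spaces along $\gamma_n$ with $\R^d$ by a parallel orthonormal basis. For $t=t_n+\ell_n^2s$, define a unitary operator $G_n(s):L^2(\R^d)\to L^2(M)$ by
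\[
(G_n(s)\phi)(\exp_{\gamma_n(t)}Y)=\Theta^{-1/2}e^{i(\xi_n\cdot Y+|\xi_n|^2(t-t_n))}\,\ell_n^{-d/2}\phi(Y/\ell_n),
\]
where $\Theta$ has pole $\gamma_n(t)$. With $R$ the curvature tensor at $\gamma_n(t)$, put
\[
\ip{A_n(s)y,y}=-\ell_n^4\ip{R(\xi_n,y)y,\xi_n}\ge0 .
\]
We require that $A_n\to A$ in $C^\infty_{\rm loc}$, which always holds along a subsequence. The \emph{limit equation} of the frame is \eqref{NLSA}. The frame is \emph{Euclidean} if $\beta=0$, and a \emph{beam frame} if $\beta>0$.

In the global setting we also allow \emph{scale-one frames} $(t_n,h_n)$, where $h_n$ is an isometry. For these, $\ell_n=1$, $G_n(s)\phi=\phi\circ h_n^{-1}$, and the limit equation is \eqref{NLS}.
\end{definition}

For a Euclidean frame $A=0$. For a beam frame $A$ is repulsive: in class (N) its kernel is the limiting direction of $\xi_n$, and in class (S) it is constant with positive trace.

We put $(G_nv)(t)=G_n(s)v(s)$ and $\widetilde w(s)=G_n(s)^{-1}w(t)$. Since $\Theta\ge1$, we have $\|G_nv\|_{L^p_{t,x}}\le\|v\|_{L^p_{s,y}}$, with equality in the limit. We write $J_n=[t_n-1,t_n+1]$ in the local setting and $J_n=\R$ in the global setting.

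\section{The Proof of the Main Theorems}\label{proofs}

Let $S(m,\tau)$ be the supremum of $\|u\|_{Z(I)}$ over solutions of mass at most $m$ on compact intervals of length at most $\tau$. Put
\[
S(m)=\lim_{\tau\to0}S(m,\tau)\ \text{ (local setting)},\qquad S(m)=\sup_\tau S(m,\tau)\ \text{ (global setting)},
\]
and $m_c=\sup\{m:S(m)<\infty\}$. By Proposition \ref{LWP}, $m_c>0$.

A \emph{critical sequence} consists of solutions $u_n$ on compact intervals $I_n\ni t_n$ such that $\limsup m(u_n)\le m_c$ and the $Z$ norms of $u_n$ on both sides of $t_n$ tend to infinity. In the local setting we also require $|I_n|\to0$. Critical sequences exist if $m_c<\infty$.

\begin{proposition}[Key proposition]\label{key}
Let $m_c<\infty$. Along a subsequence of any critical sequence, there are a frame with times $t_n$ and a function $\phi$ of mass $m_c$ such that
\[
\|u_n(t_n)-G_n(0)\phi\|_2\to0 .
\]
The maximal solution $v$ of the limit equation with data $\phi$ has infinite $Z$ norm in both time directions.
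\end{proposition}

\begin{proposition}\label{compact}
In the local setting, suppose $m_c<m_*$. Then the frame in Proposition \ref{key} is a beam frame, and the orbit of $v$ is precompact in $L^2(\R^d)$ modulo the operators $W(z)$.
\end{proposition}

\begin{proposition}\label{rigidA}
Let $A$ be repulsive. No maximal solution of \eqref{NLSA} with mass in $(0,m_*)$ has an orbit that is precompact modulo the operators $W(z)$.
\end{proposition}

\begin{proposition}\label{rigidM}
In the global setting, no nonzero maximal solution of \eqref{NLS} has an orbit that is precompact in $L^2(M)$ modulo isometries.
\end{proposition}

We also use Lemma \ref{approx} below, which embeds solutions of a limit equation in $M$.

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{key}--\ref{rigidA} show that $m_c\ge m_*$ in the local setting. So for $m<m_*$ there is $\tau>0$ with $S(m,\tau)<\infty$. Proposition \ref{LWP} and conservation of mass give (1) and (2).

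For (3), apply Lemma \ref{approx} to $e^{is}Q$ on $[0,T]$ in a Euclidean frame. This gives solutions of mass $m_*$ on intervals of length $\ell_n^2T\to0$, with $\int\!\!\int|u|^p\to T\|Q\|_p^p$. Here $T$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scat}]
Suppose $m_c<\infty$ in the global setting. By Theorem \ref{main} and Lemma \ref{approx}, every solution of the limit equation of a concentrating frame has finite $Z$ norm on its lifespan. So only scale-one frames can occur in Proposition \ref{key}. Hence there is a solution $v$ of \eqref{NLS} of mass $m_c$ with infinite norm in both time directions.

Any sequence of times in its lifespan defines a critical sequence, by restricting $v$ to large compact intervals. Proposition \ref{key} then shows that its orbit is precompact modulo isometries. This contradicts Proposition \ref{rigidM}. Thus $m_c=\infty$, and scattering follows from Proposition \ref{LWP}.
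\end{proof}

\section{Dispersive Estimates}\label{disp}

We prove Proposition \ref{kernel}. Let $K^\psi_\la(t,x,y)$ be the kernel of $e^{it\Delta}\psi_\la$. It is $O(\la^d)$, so we may assume that $\la$ is large. By conjugation we may assume $t>0$.

\subsection{Symmetric spaces}
In class (S), spherical Fourier inversion (see \cite[\S2]{AMPVZ}) writes $K^\psi_\la$ as a constant times
\[
\int_{\mathfrak a}e^{-it(|\nu|^2+\omega_0)}\,\psi\Big(\frac{|\nu|^2+\omega_0}{\la^2}\Big)\varphi_\nu\,|\mathbf c(\nu)|^{-2}\,d\nu ,
\]
where $\omega_0$ is the bottom of the spectrum. The spherical functions satisfy $|\partial_\nu^j\varphi_\nu|\ls r^j\varphi_0\ls1$, since $\varphi_0$ decays exponentially in $r$. The density $|\mathbf c|^{-2}$ is a product of one-dimensional symbols, so $(\nu\cdot\partial_\nu)^j|\mathbf c|^{-2}=O(\la^{d-\dim\mathfrak a})$ for $|\nu|\sim\la$. Each integration by parts in $|\nu|$ therefore gains $(\la t)^{-1}$. This proves (c).

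\subsection{Short times}
Fix $N$ large, then $\alpha\in(0,\frac12)$ small, and put $L=\la^\alpha$. Let $\mathcal E_y(t)=\chi(r/L)E_N(t)$, with pole $y$, where $\chi=1$ on $[0,100]$ and $\chi$ is supported in $[0,200]$. Suppose $0<t\le2L/\la$. If $\dist(x,y)>30L$, then $K^\psi_\la(t,x,y)=O(\la^{-\infty})$ by \eqref{FS}. We claim that otherwise
\begin{equation}\label{short}
K^\psi_\la(t,x,y)=\psi_\la\mathcal E_y(t)(x)+O(\la^{-d-2}).
\end{equation}

Let $u(t)=e^{it\Delta}\psi_\la\delta_x$. By stationary phase $\mathcal E_y(s)\to\delta_y$ as $s\to0$. So the difference of the two kernels in \eqref{short} is, up to a factor $\pm i$,
\[
\int_0^t\!\int_M\big[(i\partial_s+\Delta)\mathcal E_y(s)\big]\,u(t-s)\,ds .
\]
We have $\int_{r\le200L}\Theta^{-1}\sim L^d$. By Lemma \ref{temp}, the term \eqref{Eerr} therefore contributes $O(t^{N+1-d/2}L^{C_N}\la^{d/2})$. As $t\le2\la^{-1/2}$, this is $O(\la^{-d-2})$ if $N$ is large and $\alpha C_N\le1$.

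The commutator with $\chi$ is supported in $100L\le r\le200L$, where $u(t-s)$ is $O(\la^{-\infty})$ in every Sobolev norm by \eqref{FS}. Finitely many integrations by parts against $e^{ir^2/4s}$ remove its singularity at $s=0$, so it contributes $O(\la^{-\infty})$. This proves \eqref{short}.

By Lemma \ref{temp} and the decay of $\Theta^{-1/2}$,
\[
\|H^k\mathcal E_y(t)\|_\infty\ls t^{-d/2-2k},\qquad\|H^k\mathcal E_y(t)\|_2\ls t^{-d/2-2k}L^{C_k}.
\]
For annular $\psi$ and $\la'\ge\la$, \eqref{bern} gives
\begin{equation}\label{Ehigh}
\|\psi_{\la'}\mathcal E_y(t)\|_\infty\ls t^{-d/2}(\la't)^{-2k}.
\end{equation}
Consequently, for annular $\psi$,
\begin{equation}\label{mid}
|K^\psi_\la(t)|\ls t^{-d/2}(\la t)^{-2k}+\la^{-d-2},\qquad 1/\la\le t\le2L/\la .
\end{equation}
Taking $k$ large, we get $K^\psi_\la(t)=O(\la^{-d-2})$ for $L/\la\le t\le2L/\la$.

\subsection{Long times}
We next show that, for annular $\psi$,
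\begin{equation}\label{long}
|K^\psi_\la(t,x,y)|\ls\la^{-1},\qquad L/\la\le t\le1 .
\end{equation}
In class (S) this follows from (c). So consider class (N), with $t\ge2L/\la$, and measure lengths in units of $1/\kappa$.

Let $\gamma$ be a complete geodesic through $x$ and $y$, and $\rho=\dist(\cdot,\gamma)$. For a unit vector $z$, let $\rho_s=\rho_s(z)$ be the value of $\rho$ at arclength $s$ along the geodesic tangent to $z$. By Hessian comparison, $\rho_s$ is convex in $s$ and $(\sinh\rho_s)''\ge\sinh\rho_s$. Hence
\[
2\cosh l\,\sinh\rho_{s-l}\le\sinh\rho_{s-2l}+\sinh\rho_s .
\]
We can therefore fix $l$ so large that
\begin{equation}\label{cat}
\rho_s\ge4\ \text{ and }\ \rho_{s-2l}\le\rho_s+2\quad\Longrightarrow\quad\rho_{s-l}\le\rho_s-3 .
\end{equation}
Define $f(z)=\min(\rho_0-5,\ \rho_{-l}-\rho_0+2)$. This function is Lipschitz on the unit tangent bundle, uniformly in $\gamma$. It has two properties.
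\begin{itemize}
\item[(i)] If $f(z)\le1$, then $f\le-1$ after flowing for any length $s\ge2l$.
\item[(ii)] If $f(z)\le1$ and $f(-z)\le1$, then $\rho_0\le6$.
\end{itemize}
Property (ii) follows from convexity. Property (i) is clear if $\rho_s\le4$. Otherwise, either $\rho_0\le6\le\rho_s+2$, or $\rho_0>\rho_{-l}$ and so $\rho_0\le\rho_s$. In both cases convexity gives $\rho_{s-2l}\le\rho_s+2$, and \eqref{cat} applies.

Put $h=1/\la$ and extend $f$ homogeneously of degree zero. Choose a symbol $0\le a\le1$ with uniformly bounded derivatives, supported in $\{f\le1,\ \frac1{10}\le|\xi|\le10\}$ and equal to $1$ on $\{f\le0,\ \frac15\le|\xi|\le5\}$. Let $\mathsf A$ be a self-adjoint semiclassical quantization of $a$, supported near the diagonal. Let $\Pi=\psi''(h^2H)$, where $0\le\psi''\le1$ equals $1$ on $[\frac15,5]$ and is supported in $[\frac19,9]$. The sharp G\aa rding inequality and Egorov's theorem \cite{Zw}, together with (i), give
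\[
\|1-\mathsf A\|\le1+Ch,\qquad (1-\mathsf A)e^{iTh\Delta}\Pi\,\mathsf A=O(h^\infty)\quad(3l\le T\le6l).
\]
These statements are uniform on $M$: the geometry is bounded, and up to $O(h^\infty)$ the operators are supported within bounded distance of the diagonal.

Let $u(t)=e^{it\Delta}\psi_\la\delta_x$, so that $u=\Pi u$. Since $x\in\gamma$, we have $(1-\mathsf A)u(0)=O(h^\infty)$. Moreover,
\[
\|(1-\mathsf A)u(t+Th)\|_2\le(1+Ch)\|(1-\mathsf A)u(t)\|_2+O(h^\infty).
\]
After $O(1/h)$ steps we obtain $u(t)=\mathsf Au(t)+O(h^\infty)$ for $3lh\le t\le1$.

Choose $\psi'$ supported in $[\frac15,5]$ and equal to $1$ on the support of $\psi$. By conjugation, $u'(t)=e^{-it\Delta}\psi'_\la\delta_y$ satisfies $u'(t)=\mathsf A'u'(t)+O(h^\infty)$ for the same times, where $\mathsf A'$ has symbol $a(x,-\xi)$. By (ii), $\mathsf A'\mathsf A=\mathsf A'\mathsf A\one_{\rho\le7}+O(h^\infty)$. With $t_1=L/\la$ we conclude that
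\[
|K^\psi_\la(t,y,x)|=|\ip{u(t_1),u'(t-t_1)}|\ls\la^{d/2}\|u(t_1)\|_{L^2(\rho\le7)}+O(\la^{-\infty}).
\]
Now $u(t_1)$ is $O(\la^{-d-2})$ pointwise by \eqref{mid}, and it is negligible outside $B(x,30L)$. The part of the tube $\{\rho\le7\}$ in this ball has volume $O(L)$. This proves \eqref{long}.

\subsection{Conclusion}
Part (b) follows from \eqref{mid} and \eqref{long}. For (a), choose $\la$ with $t=\la^{\alpha-1}$, and decompose the identity into $P_{\le\la}$ and annular multipliers at the frequencies $2^j\la$, $j\ge1$. By \eqref{long}, the latter contribute $O(1)$ to $K_t$.

If $\dist(x,y)\le30L$, then \eqref{short} and \eqref{Ehigh} show that the low frequencies contribute $P_{\le\la}\mathcal E_y(t)(x)+O(1)=E_N(t)+O(1)$. At larger distance, both their contribution and $E_N(t)$ are $O(1)$. \qed

\section{Approximations along Geodesics}\label{beams}

\begin{lemma}\label{approx}
Fix a frame. Let $v\in Z(S)$ solve the limit equation on a closed interval $S\ni0$. Let $u_n$ solve \eqref{NLS} with $u_n(t_n)=G_n(0)v(0)+o(1)$ in $L^2$. Then, for large $n$, $u_n$ exists on $(t_n+\ell_n^2S)\cap J_n$, and $\|u_n-G_nv\|_Z\to0$ on this interval. Also $\widetilde u_n(s)\to v(s)$ in $L^2$, locally uniformly on $S$. The same holds for the linear equations.
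\end{lemma}

\begin{proof}
For scale-one frames this is Proposition \ref{LWP}. For a concentrating frame, drop the index $n$ and write $u(t,\exp_{\gamma(t)}Y)=\Theta^{-1/2}f(t,Y)$. Then $i\partial_t+\Delta$ acts on $f$ as
\[
i\partial_t-i\big(\mathsf v\cdot\nabla+\tfrac12\dv\mathsf v\big)+\partial_j\mathbf g^{jk}\partial_k+V .
\]
Here $V$ is locally bounded, and $\mathsf v$ is the Jacobi field $\partial_t\exp_{\gamma(t)}Y$ written in normal coordinates. Taylor expansion of the Jacobi equation gives $\mathbf g^{jk}=\delta^{jk}+O(|Y|^2)$ and
\[
\mathsf v=2\xi-\tfrac23R(\xi,Y)Y+O(|\xi||Y|^3),\qquad
\mathbf g^{jk}\xi_j\xi_k=|\xi|^2+\tfrac13\ip{R(\xi,Y)Y,\xi}+O(|\xi|^2|Y|^3).
\]
Conjugation by $e^{i(\xi\cdot Y+|\xi|^2t)}$ produces the potential
\[
-|\xi|^2+\mathsf v\cdot\xi-\mathbf g^{jk}\xi_j\xi_k=-\ip{R(\xi,Y)Y,\xi}+O(|\xi|^2|Y|^3).
\]
It also produces errors $O(|\xi||Y|^2)\cdot\nabla+O(|\xi||Y|)$. Put $Y=\ell y$ and use $|\xi|\ls\ell^{-2}$. For smooth compactly supported $w$ we find
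\begin{equation}\label{conj}
\ell_n^2\,G_n^{-1}(i\partial_t+\Delta)G_nw=\big(i\partial_s+\Delta+\ip{A_n(s)y,y}\big)w+O(\ell_n),
\end{equation}
with the error supported where $w$ is. The same computation gives
\begin{equation}\label{freq}
\|(\ell_n^4H-\beta^2)G_n(s)\phi\|_2\to0,\qquad\phi\in C_0^\infty(\R^d).
\end{equation}

Suppose that $S$ is compact. Approximate $v(0)$ in $L^2$ and $F(v)$ in $L^{p'}$ by test functions, solve the inhomogeneous linear equation, and cut off the resulting Schwartz function in $y$. This gives a smooth compactly supported $w$ that is $\eps$-close to $v$ in $L^\infty L^2\cap Z(S)$. It solves \eqref{NLSA} up to a compactly supported error of size $\eps$ in $L^1L^2+L^{p'}$. By \eqref{conj}, $G_nw$ solves \eqref{NLS} up to an error of size $O(\eps)+o(1)$. Stability proves the lemma for compact $S$.

For $\phi\in C_0^\infty$ we have $\|G_n(0)\phi\|_{p'}\ls_\phi\ell_n^{2/p}$. By \eqref{decay} and density, for every $\phi\in L^2$,
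\[
\lim_{T\to\infty}\limsup_n\|e^{i(t-t_n)\Delta}G_n(0)\phi\|_{Z(J_n\cap\{|t-t_n|\ge T\ell_n^2\})}=0 .
\]
If $S$ is unbounded above, then $v(s)=U_A(s,0)v_++o(1)$ as $s\to\infty$. By the compact case, $u_n(t_n+\ell_n^2T)$ is close to the linear evolution of $G_n(0)v_+$ when $T$, and then $n$, is large. So the $Z$ norm of $u_n$ at later times is small, by Proposition \ref{LWP}(2), and so is that of $G_nv$. Negative times are treated in the same way.
\end{proof}

\begin{lemma}\label{vanish}
Fix a frame, and let $t_n\in I_n\subset J_n$. Suppose that
\[
(i\partial_t+\Delta)w_n=f_n,\qquad|f_n|\le b_n|w_n|\quad\text{on }I_n\times M,
\]
where $w_n$ is bounded in $L^\infty L^2\cap Z(I_n)$ and $b_n$ is bounded in $L^{(d+2)/2}_{t,x}$. If $\widetilde w_n(0)\wk0$, then $\widetilde{\one_{I_n}w_n}\to0$ in $L^q_{\rm loc}$ in spacetime, for every $q<p$.
\end{lemma}

\begin{proof}
Extend $w_n$ to $J_n$ as a linear solution, with $b_n=0$ outside $I_n$. Put $U_n(s,s')=G_n(s)^{-1}e^{i\ell_n^2(s-s')\Delta}G_n(s')$. By Lemma \ref{approx}, these operators and their adjoints converge strongly to the limit propagator $U$ and its adjoint.

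\emph{Linear solutions.} Let $\Omega$ be a compact spacetime set of duration at most one. Put $T_n=\one_\Omega U_n(\cdot,0)$ and $T=\one_\Omega U(\cdot,0)$. By Proposition \ref{kernel}(a), the kernel of $U_n(s,s')$ is $O(|s-s'|^{-d/2})$ on $\Omega\times\Omega$. In a concentrating frame, its phase is
\[
\frac{\dist(\exp_{\gamma_n(t)}\ell_ny,\ \exp_{\gamma_n(t')}\ell_ny')^2}{4\ell_n^2(s-s')}-\ell_n\xi_n\cdot(y-y')+\text{const}.
\]
For fixed $s\ne s'$, this has zero gradient at $y=y'=0$ and locally bounded Hessian. So the kernels are equicontinuous in $(y,y')$, up to $O(\ell_n^d)$, and they converge locally uniformly. In a scale-one frame they do not depend on $n$.

By dominated convergence, the part of $T_nT_n^*$ with $|s-s'|\ge\delta$ converges in Hilbert--Schmidt norm. The remaining part has norm at most $2\delta$, by unitarity. Thus $T_nT_n^*\to TT^*$ in norm, and $TT^*$ is compact.

If $\phi_n\wk0$, then $e_n=T_n\phi_n\wk0$. Hence $\|T_n^*e_n\|\to0$, and $\|e_n\|^2=\ip{\phi_n,T_n^*e_n}\to0$. So bounded sequences of linear solutions are precompact in $L^2_{\rm loc}$ in the frame.

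\emph{The general case.} The functions $f_n$ are bounded in $L^{p'}$. Divide time into $k$ intervals on which their norm is $O(k^{-1/p'})$. On each, $w_n$ is within $O(k^{-1/p'})$ of a linear solution in $L^\infty L^2$. Hence $\widetilde w_n$ is precompact in $L^2_{\rm loc}$, and by interpolation in $L^q_{\rm loc}$ for $q<p$.

Let $w$ be a limit, and let $f\in L^{p'}$ and $b\in L^{(d+2)/2}$ be local weak limits of the rescaled $f_n$ and $b_n$. The exponent dual to $(d+2)/2$ is $p/2<p$, so $|f|\le b|w|$. Test Duhamel's formula for $w_n$ against the linear solutions of Lemma \ref{approx}. This gives $w(s)=-i\int_0^sU(s,s')f(s')\,ds'$. The Strichartz estimates, on intervals where $b$ is small, show that $w=0$.
\end{proof}

\begin{remark}\label{variant}
Both lemmas hold on compact time intervals if $M$ is replaced by a sequence of equations \eqref{NLSA} with uniformly repulsive $A_n\to A$, and $G_n$ by the identity. The proofs are the same: \eqref{conj} is trivial, and the kernels converge by Mehler's formula.
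\end{remark}

\section{Bilinear Estimates and the Inverse Strichartz Theorem}\label{inv}

\subsection{Bilinear estimates}
Fix $q$ with $\frac{d+3}{d+1}<q<\frac{d+2}d$. We use the following case of \cite[Theorem 1.1]{Lee}; see also \cite[\S3]{BS}, where it is applied to uniform families of phases.

\begin{theorem}[Lee]\label{Lee}
For $j=1,2$, let
\[
S_jf(s,w)=\int_{\R^d}e^{i\la\Phi(s,w,\eta)}a_j(s,w,\eta)f(\eta)\,d\eta,\qquad
\Phi=-w\cdot\eta+\tfrac12\ip{B(s)\eta,\eta}+\mathcal R .
\]
Suppose that $\Phi$ and $a_j$ range over bounded subsets of $C^\infty$, that the $a_j$ are supported in a fixed compact set, that their $\eta$-supports are at distance at least $\frac12$, and that $B'(s)\le-c<0$. If $\mathcal R$ is sufficiently small in $C^3$, then for every $\eps>0$ and $\la\ge1$,
\[
\|S_1f\,S_2g\|_{L^q(\R^{1+d})}\ls\la^{-\frac{d+1}q+\eps}\|f\|_2\|g\|_2 .
\]
\end{theorem}

Indeed, for $\mathcal R=0$ Lee's hypothesis reads $|\ip{B'(s)(\eta_1-\eta_2),\eta_1-\eta_2}|\gtrsim1$, and it is an open condition in $C^3$.

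Work in a normal chart of bounded radius. Let $\varphi(s,x,y)=\dist(x,y)^2/4s$ for $1\le s\le C$, and let $a$ be bounded in $C^\infty$ with bounded support. For small $h>0$ put
\[
\mathcal Tf(s,x)=h^{-d/4}\int e^{i\varphi(s,x,y)/h}a(s,x,y)f(y)\,dy,\qquad d\nu=h^{-d/2}\,ds\,dx .
\]
We write $f_\Gamma=\one_\Gamma f$ for a coordinate cube $\Gamma$.

\begin{lemma}\label{conc}
Let $\|f\|_2\le1$, with $f$ supported in a sufficiently small cube. Suppose $\int_E|\mathcal Tf|\,d\nu\ge c_1>0$ for a set with $\nu(E)\le1$. Then some cube $\Gamma$ of side $O(h^{1/2})$ satisfies $\|\mathcal Tf_\Gamma\|_\infty\gtrsim1$, with constants depending on $c_1$.
\end{lemma}

\begin{proof}
\emph{Step 1: one scale.} Let $f,g$ be supported in cubes of side $\varrho=Nh^{1/2}$, $N\ge1$, at distance between $\varrho$ and $C\varrho$, with $\varrho$ small. We claim that, for some $\delta>0$,
\begin{equation}\label{bil}
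\|\mathcal Tf\,\mathcal Tg\|_{L^q(\nu)}\ls N^{-\delta}\|f\|_2\|g\|_2 .
\end{equation}

Let $y_0$ be the center of the first cube. Replace $x$ by the variable $v=-\partial_y\varphi(s,x,y_0)$, so that $x=\exp_{y_0}(2sv^\sharp)$. Denote the phase in these variables by $\hat\varphi(s,v,y)$, and put $\pi(y)=\nabla_x\varphi(s,x,y)$. We have $\partial_s\varphi=-|\pi(y)|^2$ and $\partial_sx=2\pi(y_0)$. Therefore
\[
\partial_s\hat\varphi=|\pi(y_0)|^2-|\pi(y)-\pi(y_0)|^2 .
\]
There are no conjugate points, so $d\pi$ is uniformly invertible. Hence $B(s,v)=\partial_y^2\hat\varphi(s,v,y_0)$ satisfies $\partial_sB\le-c$.

For $v_0\in\varrho\mathbb Z^d$, put $v=v_0+\varrho w$ and $y=y_0+\varrho\eta$, with $|w|\ls1$. Taylor's formula gives, in $C^\infty$,
\[
\varrho^{-2}\big[\hat\varphi(s,v,y)-\hat\varphi(s,v,y_0)+\varrho v_0\cdot\eta\big]=-w\cdot\eta+\tfrac12\ip{B(s,v_0)\eta,\eta}+O(\varrho).
\]
So on this box $|\mathcal Tf|=N^{d/2}|S_1f_{v_0}|$, with $\la=N^2$ and $f_{v_0}(\eta)=\varrho^{d/2}e^{-i\varrho v_0\cdot\eta/h}f(y_0+\varrho\eta)$. The same holds for $g$ and $S_2$. Here the amplitudes include smooth cutoffs to slightly enlarged cubes, and $d\nu\sim N^d\,ds\,dw$.

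Put $\mathsf m_f(v_0)=\|(1+|\zeta|/N^2)^{-d}\widehat{f_{v_0}}(\zeta)\|_{L^2_\zeta}$. The modulations $\varrho v_0/h$ range over $N^2\mathbb Z^d$, so $\sum_{v_0}\mathsf m_f(v_0)^2\ls\|f\|_2^2$. By nonstationary phase, the frequencies $|\zeta|\ge CN^2$ contribute $O(N^{-\infty})\mathsf m_f(v_0)$ to $S_1f_{v_0}$. The remaining part of $f_{v_0}$ has $L^2$ norm $O(\mathsf m_f(v_0))$. Theorem \ref{Lee} thus bounds the left side of \eqref{bil} on the box by
\[
N^{d+\frac dq-\frac{2(d+1)}q+2\eps}\,\mathsf m_f(v_0)\,\mathsf m_g(v_0).
\]
The exponent is negative for small $\eps$, because $q<(d+2)/d$. Summing over $v_0$ by Cauchy--Schwarz proves \eqref{bil}.

\emph{Step 2: summation.} We have $\int_E|\mathcal Tf|^2d\nu\ge c_1^2$. Expand $|\mathcal Tf|^2$ by a Whitney decomposition of the pairs $(y,y')$, stopping at cubes of side $N_0h^{1/2}$. By \eqref{bil}, H\"older's inequality and $\nu(E)\le1$, the separated pairs contribute $O(N_0^{-\delta})$ in total. Fix $N_0$ large. The adjacent pairs at the last scale then give
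\[
1\ls\Big(\int_E\sum_\Gamma|\mathcal Tf_\Gamma|^2d\nu\Big)^2\le\sum_{\Gamma,\Gamma'}\int_E|\mathcal Tf_\Gamma\,\mathcal Tf_{\Gamma'}|^2d\nu ,
\]
where $\Gamma,\Gamma'$ have side $N_0h^{1/2}$. Note that $\|\mathcal Tf_\Gamma\|_\infty\ls\|f_\Gamma\|_2$ and $q<2$.

A pair at distance at least $N_1h^{1/2}$, with $N_1\gg N_0$, lies in a Whitney pair of side $\gtrsim N_1h^{1/2}$. By \eqref{bil}, it contributes $O(N_1^{-\delta q})\|f_\Gamma\|_2^2\|f_{\Gamma'}\|_2^2$. The other pairs contribute $O(N_1^d)\sup_\Gamma\|\mathcal Tf_\Gamma\|_\infty^2$ in total. Taking $N_1$ large proves the lemma.
\end{proof}

\subsection{The inverse Strichartz theorem}

\begin{proposition}\label{inverse}
Let $u_n$ be linear solutions of bounded mass with $\|u_n\|_{Z(I_n)}\gtrsim1$. In the local setting assume $|I_n|\to0$. Then, along a subsequence, there is a frame with $t_n\in I_n$ such that $\widetilde u_n(0)\wk\phi\ne0$.
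\end{proposition}

\begin{proof}
By \eqref{ell2} and $p>2$, we may assume $|I_n|\le1$. We drop the index $n$ and write $Tf=e^{it\Delta}f$ on $I$.

\emph{Step 1: one level set.} Let $|g|\le\one_E$ and $|g'|\le\one_{E'}$, where $|E|\le\tau^{1+d/2}$, $|E'|\le\tau'^{\,1+d/2}$ and $\tau\le\tau'$. Divide time into intervals of length $\sigma$. For distant intervals use the dispersive estimate. For equal or adjacent ones, use the Strichartz estimate for $g$ and Minkowski's inequality for $g'$. This gives
\[
|\ip{T^*g,T^*g'}|\ls\sigma^{-d/2}|E||E'|+\sigma^{1/2}|E|^{1/p'}|E'|^{1/2}.
\]
For $\sigma=\tau^{1/4}\tau'^{\,3/4}$, the right side is $O\big((\tau/\tau')^{1/8}(\tau\tau')^{(1+d/2)/p'}\big)$. Decomposing a function into dyadic layers and using Schur's test, we see that $T^*$ maps the Lorentz space $L^{p',2}_{t,x}$ to $L^2$. Thus $\|u\|_{L^{p,2}}\ls1$.

Since $\|u\|_p^p\ls\|u\|_{L^{p,\infty}}^{p-2}\|u\|_{L^{p,2}}^2$, there are $\tau>0$ and $E\subset I\times M$ with
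\begin{equation}\label{level}
|E|=\tau^{1+d/2},\qquad|u|\gtrsim\tau^{-d/4}\ \text{ on }E .
\end{equation}
With $g=\one_Eu/|u|$, this implies $\|T^*g\|_2^2\gtrsim\tau|E|$. By unitarity, the times $|t-t'|\le\delta\tau$ contribute at most $2\delta\tau|E|$ to $\|T^*g\|_2^2$. Hence $\tau\ls|I|$, and for small fixed $\delta$,
\begin{equation}\label{EE}
\iint_{E\times E,\ |t-t'|>\delta\tau}|K_{t-t'}(x,x')|\gtrsim\tau|E| .
\end{equation}

\emph{Step 2: high frequencies.} Let $\la\ge\Lambda/\tau$. The operator $(1-P_{\le\la})^2$ is a dyadic sum of annular multipliers. The same splitting of time and Proposition \ref{kernel}(b) give, for any $\delta'\ge1/\Lambda$ and $|g|\le\one_E$,
\[
\|(1-P_{\le\la})T^*g\|_2^2\ls\big(\delta'+\delta'^{\,-1-d/2}\Lambda^{-1}\big)\tau|E| .
\]
By duality, uniformly for $\|f\|_2\ls1$,
\begin{equation}\label{high}
\int_E|e^{it\Delta}(1-P_{\le\la})f|=o(1)\,\tau^{1+d/4}\qquad(\Lambda\to\infty).
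\end{equation}

Suppose $\tau\sim1$, which can happen only in the global setting. By \eqref{level} and \eqref{high}, $|P_{\le\la}u(t_n,x_n)|\gtrsim1$ at some point, for a fixed $\la$. Choose isometries $h_n$ taking a base point $o$ to $x_n$. Testing against $P_{\le\la}\delta_o$ shows that the weak limit in this scale-one frame is nonzero.

\emph{Step 3: localization.} We may now assume $h:=\tau\to0$. By Proposition \ref{kernel}(a), the pairs with $|t-t'|\ge\Lambda h$ or $\dist(x,x')\ge\Lambda$ contribute a small fraction of \eqref{EE} when $\Lambda$ is large. On the others, $|K|\ls h^{-d/2}$. So there are an interval $J$ of length $O(h)$ and a ball $B$ of bounded radius with $|E\cap(J\times B)|\gtrsim|E|$. Replace $E$ by this intersection, and choose $t_0$ with $h\le t-t_0\ls h$ on $J$.

Consider the part of $u(t_0)$ at distance at least $C\Lambda$ from $B$. Its frequencies below $\Lambda/h$ are negligible on $J\times B$ by \eqref{FS}, and its other frequencies are controlled by \eqref{high}. Fix $\Lambda$ large and divide the remaining region into $O(1)$ small cubes. For the restriction $f$ of $u(t_0)$ to one of them,
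\[
\int_E|e^{i(t-t_0)\Delta}f|\gtrsim h^{1+d/4}.
\]

\emph{Step 4: the wave packet.} Put $t=t_0+hs$. By Proposition \ref{kernel}(a), $h^{d/4}e^{i(t-t_0)\Delta}f=\mathcal Tf+O(h^{d/4})$ on $J\times B$, for an operator $\mathcal T$ as in Lemma \ref{conc}. That lemma gives a point $(s,x)$ and a cube $\Gamma$ of side $O(h^{1/2})$ with
\[
\Big|h^{-d/4}\int_\Gamma e^{i\varphi(s,x,y)/h}a(s,x,y)\,u(t_0,y)\,dy\Big|\gtrsim1 .
\]
Let $y_0$ be the center of $\Gamma$, and put $\ell=h^{1/2}$ and $\xi=-\nabla_y\varphi(s,x,y_0)/h$. Then $\ell^2|\xi|\ls1$. In the frame $(t_0,y_0,\xi,\ell)$, the linear part of the phase cancels and the rest is bounded in $C^1_{\rm loc}$. So the test functions above form a precompact set in $L^2(\R^d)$, and the weak limit of $\widetilde u(0)$ is nonzero.

Finally, some time in $I$ is within $O(\ell^2)$ of $t_0$. Shifting the frame to that time changes the weak limit by a unitary operator, by Lemma \ref{approx}.
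\end{proof}

\begin{corollary}\label{nlinv}
The same conclusion holds for solutions $u_n$ of \eqref{NLS} of bounded mass with $\|u_n\|_{Z(I_n)}=1$.
\end{corollary}

\begin{proof}
Let $a_n$ be the left endpoint of $I_n$. By Proposition \ref{LWP}(2), we can apply Proposition \ref{inverse} to $e^{i(t-a_n)\Delta}u_n(a_n)$. Let $\phi\ne0$ be the resulting weak limit. Suppose that $\widetilde u_n(0)\wk0$ in the same frame. Lemmas \ref{approx} and \ref{vanish} then give
\[
\int_{a_n}^{t_n}\ip{F(u_n(t)),e^{i(t-t_n)\Delta}G_n(0)\phi}\,dt\to0 .
\]
By Duhamel's formula the two weak limits agree, which is a contradiction.
\end{proof}

\section{Proof of Propositions \ref{key} and \ref{compact}}\label{seckey}

\begin{proof}[Proof of Proposition \ref{key}]
Apply Corollary \ref{nlinv} on the interval starting at $t_n$ on which $u_n$ has $Z$ norm one. This gives a frame with times $t_n'$ in that interval such that
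\[
u_n(t_n')=G_n(0)\phi'+r_n,\qquad\phi'\ne0,\qquad G_n(0)^{-1}r_n\wk0 .
\]
In particular $\limsup m(r_n)\le m_c-m(\phi')<m_c$. Let $v'$ be the maximal solution of the limit equation with data $\phi'$. Let $V_n$ and $W_n$ solve \eqref{NLS} with data $G_n(0)\phi'$ and $r_n$ at time $t_n'$. By the definition of $m_c$, $W_n$ exists on $I_n$ and is bounded in $Z(I_n)$.

Suppose $m(\phi')<m_c$. By Lemma \ref{approx}, the $Z$ norm of $v'$ on any compact interval is at most $S(m(\phi'))$. So $v'\in Z(\R)$, and $V_n=G_nv'+o(1)$ in $Z(I_n)$. By Lemma \ref{vanish}, $\widetilde W_n\to0$ in $L^q_{\rm loc}$ for $q<p$. Approximating $v'$ in $L^p$ by bounded functions of compact support, we get
\[
\|F(V_n+W_n)-F(V_n)-F(W_n)\|_{L^{p'}}\ls\big\||V_n|^{4/d}|W_n|+|W_n|^{4/d}|V_n|\big\|_{L^{p'}}\to0 .
\]
By stability, $u_n$ is bounded in $Z(I_n)$, which is false. Hence $m(\phi')=m_c$ and $r_n\to0$.

If $v'$ had finite norm in one time direction, Lemma \ref{approx} would bound the norm of $u_n$ on that side of $t_n'$. So both norms are infinite. Since $\|u_n\|_{Z([t_n,t_n'])}\le1$, Lemma \ref{approx} shows that $(t_n-t_n')/\ell_n^2$ stays in a compact subset of the lifespan of $v'$. Let $s_0$ be a limit point. Shifting the frame to the times $t_n$ proves the proposition, with $\phi$ equal to $v'(s_0)$ up to a constant phase.
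\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Since $m_c<m_*$, Theorem \ref{Dodson} excludes Euclidean frames. This applies to every critical sequence.

Let $s_k$ be a sequence in the lifespan of $v$. Choose $\phi_k\in C_0^\infty$ within $1/k$ of $v(s_k)$ in $L^2$, supported in $|y|\le R_k$ with $R_k\ge k$. For $n=n_k$, write $\ell=\ell_{n_k}$, $t_k'=t_{n_k}+\ell^2s_k$, $x=\gamma_{n_k}(t_k')$ and $G=G_{n_k}(s_k)$. By Lemma \ref{approx} and \eqref{freq}, we can take $n_k$ so large that
\[
\|u_{n_k}(t_k')-G\phi_k\|_2\le2/k,\qquad\|(\ell^4H-\beta^2)G\phi_k\|_2\le1/k,\qquad\ell R_k^3\le1/k,
\]
and that $u_{n_k}$ has norm at least $k$ on each side of $t_k'$. This is again a critical sequence. So, along a subsequence,
\[
u_{n_k}(t_k')=G'\phi'+o(1)
\]
in a beam frame $(t_k',x',\xi',\ell')$ with parameter $\beta'>0$. We compare the two descriptions.

The spectral measure of $\ell^4H$ for $u_{n_k}(t_k')$ converges to a point mass at $\beta^2$. That of $\ell'^{\,4}H$ converges to a point mass at $\beta'^{\,2}$. Hence $\ell'/\ell$ has a positive finite limit. The supports overlap, so $x'=\exp_x(\ell a_k)$ with $|a_k|\le2R_k$.

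If $\exp_x(\ell y)=\exp_{x'}(\ell'y')$ and $y'$ is bounded, then
\[
y=a_k+(\ell'/\ell)O_ky'+O(\ell^2R_k^3),
\]
where the orthogonal matrix $O_k$ is parallel transport. The error in the derivative is $O(\ell^2R_k^2)$. Thus the phase $\ell'\xi'\cdot y'$ is affine in $y$, up to an error $O(|\xi'|\ell^3R_k^3)=O(1/k)$. Passing to a subsequence along which $O_k$ converges, and approximating $\phi'$ by test functions, we obtain
\[
v(s_k)=G^{-1}G'\phi'+o(1)=e^{i\theta_k}W(a_k,\eta_k)\phi''+o(1)
\]
for some $\theta_k,\eta_k$. Here $\phi''$ is a fixed rotation and dilation of $\phi'$.
\end{proof}

\section{Proof of Propositions \ref{rigidA} and \ref{rigidM}}\label{rigid}

\subsection{Differences of a compact solution}
Suppose that $v$ is a counterexample to Proposition \ref{rigidA}, of mass $m$. Choose $\zeta(s)$ so that $|\ip{v(s),W(\zeta)e^{-|y|^2}}|$ is at least half its supremum over $\zeta$. Since $W(z)\to0$ weakly as $|z|\to\infty$, we then have
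\[
v(s)=W(\zeta(s))k(s),\qquad\{k(s)\}\text{ precompact in }L^2 .
\]
By compactness and Proposition \ref{LWP}, $v$ is global and $\|v\|_{Z([s-1,s+1])}\ls1$.

Given times $s_n$, the functions
\[
v_n(s)=W\big(-\mathcal F(s_n+s,s_n)\zeta(s_n)\big)v(s_n+s)
\]
solve \eqref{NLSA} with matrices $A(s_n+\cdot)$ and data $k(s_n)$. By Remark \ref{variant}, a subsequence converges in $C([-1,1];L^2)\cap Z([-1,1])$. Comparing with the compactness of $k$, we get
\begin{equation}\label{drift}
|\zeta(s)-\mathcal F(s,s')\zeta(s')|\ls1\qquad(|s-s'|\le1).
\end{equation}

Fix a time $s_0$ and a trajectory $z(s)$. We compare $v$ with its translate by setting
\[
w(s)=e^{-i\sigma(z(s_0),\zeta(s_0))}W(z(s))v(s)-v(s)=W(\zeta(s))\big(e^{i\theta(s)}W(z(s))-1\big)k(s).
\]
Here $\theta(s)=\sigma(z(s),\zeta(s))-\sigma(z(s_0),\zeta(s_0))$. Since $\mathcal F$ preserves $\sigma$, \eqref{drift} gives
\begin{equation}\label{theta}
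\theta(s_0)=0,\qquad|\theta(s)-\theta(s')|\ls|z(s)|\quad(|s-s'|\le1).
\end{equation}
Both $v$ and $v+w$ are solutions. Put
\[
g(s)=\|F(v+w)-F(v)\|_{L^{p'}([s-1,s+1]\times\R^d)} .
\]
By the Strichartz estimates,
\begin{equation}\label{lip}
g(s)+\|w\|_{L^\infty L^2\cap Z([s-1,s+1])}\ls\|w(s)\|_2\ls1 .
\end{equation}

\begin{lemma}\label{gain}
For every $\eps>0$ there is $C_\eps$, independent of $s$, $s_0$ and $z$, such that
\[
g(s)\le\eps\|w(s)\|_2+C_\eps\big(|z(s)|+|\theta(s)|\big).
\]
\end{lemma}

\begin{proof}
Suppose this fails for some $\eps$ and with $C_\eps=n$, for each $n$. Translate in time and apply the Weyl symmetry as above. We obtain $v_n$ converging in $Z([-1,1])$, and differences $w_n$ with $w_n(0)=(e^{i\theta_n}W(z_n)-1)k(s_n)$. By \eqref{lip}, $|z_n|+|\theta_n|=o(\|w_n(0)\|_2)$. In particular $w_n\to0$ in $Z$.

Pairing with Schwartz functions shows that $\hat w_n=w_n/\|w_n(0)\|_2$ satisfies $\hat w_n(0)\wk0$. By Lemma \ref{vanish} and Remark \ref{variant}, $\hat w_n\to0$ in $L^2_{\rm loc}$. The functions $b_n=(|v_n|+|w_n|)^{4/d}$ converge in $L^{(d+2)/2}$, and $\hat w_n$ is bounded in $Z$. Hence $\|b_n\hat w_n\|_{L^{p'}}\to0$. This says that $g=o(\|w_n(0)\|_2)$, a contradiction.
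\end{proof}

By compactness and \eqref{decayA}, $U_A(s_0,s)w(s)\wk0$ as $s\to\pm\infty$. So $w(s_0)$ is the weak limit both of its forward and of its backward Duhamel integral. Pair the two and divide time into unit intervals. The Strichartz estimate and \eqref{decayA} give
\[
\|w(s_0)\|_2^2\ls\sum_{j,l\ge0}e^{-c(j+l)}g(s_0+j)\,g(s_0-l),
\]
and therefore
\begin{equation}\label{DD}
\|w(s_0)\|_2\ls\sum_{j\in\mathbb Z}e^{-c|j|}g(s_0+j).
\end{equation}

\subsection{Regularity}
Put
\[
\omega(\delta)=\sup_s\,\sup_{|z|\le\delta}\|(W(z)-1)k(s)\|_2 .
\]
Define $\omega_0$ and $\omega_\pm$ in the same way, with $z$ restricted to $V_0\times\{0\}$ and to $E^\pm(s)$ respectively. These functions are bounded. In each step below, $|z(s_0)|\le\delta$.

\emph{A H\"older bound.} For some $\Lambda$ we have $|z(s_0+j)|+|\theta(s_0+j)|\le Ce^{\Lambda|j|}\delta$. Fix $0<\nu\le1$ with $\nu\Lambda<c$. By Lemma \ref{gain}, \eqref{DD} and $g\ls1$,
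\[
\omega(\delta)\le C\eps\sum_je^{-c|j|}\omega(Ce^{\Lambda|j|}\delta)+C_\eps\delta^\nu .
\]
For $\delta_1>0$, the number $B=\sup_\delta\omega(\delta)/(\delta+\delta_1)^\nu$ is finite and satisfies $B\le C\eps B+C_\eps$. Take $\eps$ small and let $\delta_1\to0$. This gives $\omega(\delta)\ls\delta^\nu$.

\emph{Flat directions.} If $z(s_0)\in V_0\times\{0\}$, the trajectory is constant and $|\theta(s_0+j)|\ls|j|\delta$. Lemma \ref{gain} and \eqref{DD} give $\omega_0(\delta)\le C\eps\,\omega_0(\delta)+C_\eps\delta$. So $\omega_0(\delta)\ls\delta$.

\emph{Hyperbolic directions.} Let $z(s_0)\in E^-(s_0)$. Fix an integer $T$ such that the flow for time $T$ contracts $E^-$ by a factor of two. Duhamel's formula, Lemma \ref{gain} and \eqref{lip} give
\[
\|w(s_0)\|_2\le\|w(s_0+T)\|_2+C\sum_{j=0}^Tg(s_0+j)\le\omega_-(\delta/2)+C_T\eps\|w(s_0)\|_2+C_{T,\eps}\delta .
\]
For small $\eps$, it follows that $\omega_-(\delta)\le2^{\nu/2}\omega_-(\delta/2)+C\delta$. Iterating, and using the H\"older bound,
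\[
\omega_-(\delta)\ls2^{j\nu/2}(2^{-j}\delta)^\nu+\delta .
\]
Letting $j\to\infty$ gives $\omega_-(\delta)\ls\delta$. Running time backward gives $\omega_+(\delta)\ls\delta$.

By \eqref{split}, $\|(W(z)-1)k(s)\|_2\ls|z|$ for all $z\in\R^d\times V_1$. If $y_1$ denotes the component of $y$ in $V_1$, this means that
\begin{equation}\label{H1}
\sup_s\big(\|\nabla k(s)\|_2+\|y_1k(s)\|_2\big)<\infty .
\end{equation}
Taking difference quotients in \eqref{lip}, we also find that $\nabla v$ and $y_1v$ lie in $Z$ on bounded time intervals.

\subsection{The interaction virial estimate}
Put $\rho=|v|^2$ and $J=\im(\bar v\nabla v)$. The regularity just obtained justifies, by mollification, the conservation laws $\partial_s\rho=-2\dv J$ and
\[
\partial_sJ_j=-2\partial_l\re(\partial_jv\,\partial_l\bar v)+\tfrac12\partial_j\Delta\rho-\tfrac{2\mu}{d+2}\partial_j|v|^p+2(Ay)_j\rho .
\]
All the densities in them are integrable. Let $a$ be smooth, radial and convex, equal to $|x|^2/2$ for $|x|\le1$ and affine in $|x|$ for large $|x|$. Put $a^R=R^2a(\cdot/R)$ and
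\[
\mathcal M(s)=\iint\nabla a^R(x-y)\cdot J(x)\rho(y)\,dx\,dy .
\]
Since $\nabla a^R$ is odd, $\mathcal M$ is unchanged if $v$ is replaced by $k$. So $|\mathcal M|\ls R$ by \eqref{H1}. Differentiating and symmetrizing,
\begin{align*}
\mathcal M'={}&\iint\partial_j\partial_la^R\;\mathcal B_{jl}
+\frac{2\mu}{d+2}\iint\Delta a^R\,|v(x)|^p\rho(y)\\
&-\frac12\iint\Delta^2a^R\,\rho(x)\rho(y)+\iint\nabla a^R\cdot A(s)(x-y)\,\rho(x)\rho(y),
\end{align*}
where $a^R$ is evaluated at $x-y$, and
\[
\mathcal B_{jl}e_je_l=\tfrac12\big|e\cdot(\nabla_x-\nabla_y)[v(x)v(y)]\big|^2+\tfrac12\big|e\cdot(\nabla_x+\nabla_y)[v(x)\bar v(y)]\big|^2\ge0 .
\]
The last term of $\mathcal M'$ is nonnegative because $A\ge0$, and the third is $O(R^{-2})$. The first two are unchanged if $v$ is replaced by $k$. Call their sum $\mathcal I_R(k(s))$.

We claim that $\liminf_{R\to\infty}\inf_s\mathcal I_R(k(s))>0$. Let $R_n\to\infty$ and let $s_n$ be arbitrary. Along a subsequence, $k(s_n)\to k$ in $L^2\cap L^p$ and weakly in $H^1$, with $m(k)=m$. Put $\eta=m^{-1}\int\im(\bar k\nabla k)$ and $k_*=e^{-i\eta\cdot y}k$. Convexity of $a$ and weak lower semicontinuity give
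\[
\liminf_n\mathcal I_{R_n}(k(s_n))\ge2m\Big(\|\nabla k_*\|_2^2+\frac{\mu d}{d+2}\|k_*\|_p^p\Big).
\]
This is positive if $\mu=1$. If $\mu=-1$, it is positive because $m<m_*$, by the sharp Gagliardo--Nirenberg inequality \cite{Wei}
\[
\frac d{d+2}\|f\|_p^p\le\Big(\frac{\|f\|_2}{\|Q\|_2}\Big)^{4/d}\|\nabla f\|_2^2 .
\]
This proves the claim. For large fixed $R$ we thus have $\mathcal M'\ge c>0$ for all time, while $\mathcal M$ is bounded. This contradiction proves Proposition \ref{rigidA}. \qed

\subsection{Proof of Proposition \ref{rigidM}}
Let $u$ be a counterexample. It is global, with $\|u\|_{Z([t-1,t+1])}\ls1$. For $0<\tau\le1$ put $w=u(\cdot+\tau)-u$. Define $g$ as before, so that \eqref{lip} holds. Suppose that, for some $\gamma\in\{\frac12,1\}$,
\begin{equation}\label{weak}
|\ip{w(t),\phi}|\ls\tau^\gamma\big(\|\phi\|_{H^2}+\|\phi\|_\infty\big)
\end{equation}
for all $t$, $\tau$ and $\phi$. We show that then $\omega(\tau):=\sup_t\|w(t)\|_2\ls\tau^\gamma$.

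The proof of Lemma \ref{gain} applies, with scale-one frames and with \eqref{weak} providing the weak convergence. It gives $g(t)\le\eps\|w(t)\|_2+C_\eps\tau^\gamma$.

Fix $\la$ large and put $\Pi=1-P_{\le\la}$. By Proposition \ref{kernel}(c) and interpolation, $\|\Pi e^{it\Delta}\|_{p'\to p}\ls|t|^{-3}$ for $|t|\ge1$. By compactness and \eqref{decay}, $e^{-it\Delta}w(t)\wk0$ as $t\to\pm\infty$. Pairing the two Duhamel integrals,
\[
\ip{\Pi w(t),w(t)}\ls\sum_{j,l\ge0}(1+j+l)^{-3}g(t+j)\,g(t-l)\ls\sup g^2 .
\]
Also $\|P_{\le\la}w(t)\|_2\ls\tau^\gamma$ by \eqref{weak}. Hence $\omega^2\ls\tau^\gamma\omega+(\eps\omega+C_\eps\tau^\gamma)^2$, and so $\omega(\tau)\ls\tau^\gamma$.

We apply this twice. Since $|F(u)|\ls|u|+|u|^{1+p/2}$, we have
\[
|\ip{F(u),\phi}|\ls\|\phi\|_2+\|u\|_p^{p/2}\|\phi\|_\infty .
\]
Integrating the equation over a time $\tau$ gives \eqref{weak} with $\gamma=\frac12$. By \eqref{lip}, $u$ is then bounded in $B^{1/2}_{p,\infty}(I;L^p(M))$ on unit intervals $I$. As $\frac12>\frac1p$, it follows that $u\in L^\infty_tL^p_x$. So $F(u)\in L^\infty_tL^{p'}_x$, and \eqref{weak} holds with $\gamma=1$. Therefore $\partial_tu\in L^\infty_tL^2_x$.

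The potential $|u|^{4/d}$ is bounded in $L^{(d+2)/2}(M)$. By the Sobolev inequality it is infinitesimally $H$-bounded, uniformly in time. So $H+|u|^{4/d}$ is essentially self-adjoint on $C_0^\infty(M)$, with domain $H^2$. The equation $(H+|u|^{4/d})u=i\partial_tu$ now gives $u\in L^\infty_tH^2_x$.

Let $b$ be a Busemann function on $M$. It is smooth and convex, with $|\nabla b|=1$. Its gradient is invariant under a transitive group of isometries, so $\Hess b$ is bounded and $\Delta b$ is constant. The bound $\Delta r\ge\sqrt{c_0}$ shows that this constant is positive. The Morawetz identity reads
\[
\frac d{dt}\im\int_M\bar u\,\ip{\nabla b,\nabla u}=2\int_M\Hess b(\nabla u,\nabla\bar u)+\frac{2\Delta b}{d+2}\int_M|u|^p .
\]
The differentiated quantity is bounded, so $u\in Z(\R)$. Then $u$ scatters. But $e^{-it\Delta}u(t)\wk0$ by compactness, so $u=0$. \qed

\end{document}
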